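\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\sech}{\operatorname{sech}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Free boundary CMC surfaces of fixed topology]{Superpolynomially many free boundary minimal and CMC surfaces of fixed topology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53A10, 53C42, 35R35}

\begin{document}
\begin{abstract}
We prove that the number of noncongruent embedded free boundary minimal surfaces in the unit ball, with genus $g$ and any fixed number of boundary components, grows faster than every power of $g$. The same holds for small constant mean curvature and small ambient curvature. We discuss applications to isotopy classes of free boundary minimal surfaces and to closed minimal surfaces in the round three-sphere.
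\end{abstract}
\maketitle

\section{Introduction}
Free boundary surfaces of constant mean curvature (CMC) are the equilibrium interfaces between two media in a container. In the unit ball $B^3$, the simplest minimal ones are determined by their topology: a disk is equatorial \cite{Nit}, and an embedded annulus is the critical catenoid \cite{PZ}. Bettiol, Piccione and Santoro \cite{BPS} deformed these two surfaces, varying both the mean curvature $h$ and the curvature $\lambda$ of the ball $B^3_\lambda$, and raised the problem of doing so for more complicated topology.

By now every topological type is known to occur in $B^3$ \cite{KKMS}, and the embedded minimal surfaces of each type form a compact space \cite{FL}. It is natural to ask how large this space is, and how much of it survives when $h$ and $\lambda$ vary. Our main result is that it is much larger than previous constructions indicate.

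\begin{mainthm}
There is $c>0$ such that, for every sufficiently large $g$ and every $1\le b\le c\,(g/\log g)^{1/3}$, the unit ball contains at least
\[
\exp\big(c\,(g/\log g)^{1/3}\big)
\]
pairwise noncongruent embedded free boundary minimal surfaces with genus $g$ and $b$ boundary components. The same is true of free boundary surfaces with constant mean curvature $h$ in $B^3_\lambda$, for all $(h,\lambda)$ in a neighborhood of $(0,0)$ that depends on $(g,b)$.
\end{mainthm}

Carlotto, Schulz and Wiygul found noncongruent surfaces with the same topology and symmetry group \cite{CSW1}, and arbitrarily many with the same topology \cite{CSW2}. Karpukhin, Kusner, McGrath and Stern \cite{KKMS} obtained a lower bound that is linear in the genus. We know of no earlier bound that is superpolynomial.

Two further results follow from the same construction. For infinitely many topological types, a number of surfaces of the above order can be chosen pairwise \emph{nonisotopic} (Theorem~\ref{thm:isotopy}). For infinitely many $g$, the round sphere $S^3$ contains at least $\exp(c\,(g/\log g)^{1/3})$ noncongruent closed embedded minimal surfaces of genus $g$ (Theorem~\ref{thm:sphere}). There too, the lower bounds known to us are polynomial; see \cite{Ket,KKMS}.

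Our surfaces consist of $N$ nearly flat disks, with consecutive disks joined by rings of $m$ small necks. Such \emph{stackings} were introduced by Wiygul \cite{Wiy} for Clifford tori, after the doubling of Kapouleas and Yang \cite{KY}. Disks joined by half-necks along the boundary appear in \cite{FPZ,KW} and, for arbitrary $N$, in \cite{CSW2}. The use of singular Jacobi fields and of their mismatch with catenoids is Kapouleas' linearized doubling \cite{Kap,KM}, and the horizontal balancing of necks goes back to Traizet \cite{Tra}.

Two features are new. First, the kind of ring may be chosen almost freely in each layer, which gives exponentially many choices in $N$. Second, the construction is uniform in $N$ and in these choices: it needs only $m\ge KN^2\log m$, with $K$ universal. The necks are then smaller than a large negative power of $m$, so that polynomial losses in the analysis do no harm. The matching conditions are solved by combining the Perron--Frobenius theorem with a degree argument. In particular, the deformation in $(h,\lambda)$ does not require the equivariant nondegeneracy assumed in \cite{BPS}.

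The paper is organized as follows. Section~\ref{sec:basic} fixes notation. The singular Jacobi fields are studied in Section~\ref{sec:singular}, and are used in Section~\ref{sec:approx} to build approximate solutions. Section~\ref{sec:linear} treats the linearized problem. The precise existence result (Theorem~\ref{thm:main}) is stated and proved in Section~\ref{sec:existence}. Sections~\ref{sec:ball} and \ref{sec:sphere} contain the applications to $B^3$ and $S^3$.

\section{Stackings of the equatorial disk}\label{sec:basic}

\subsection{Basic definitions}
Write points of $\R^3$ as $(y,z)\in\mathbb C\times\R$, let $D=\{|y|\le1\}$, and put $\varrho=|y|$. The unit ball $B^3_\lambda$ in the space form of curvature $\lambda$ is identified with $B^3$ by geodesic polar coordinates. A \emph{free boundary CMC surface} is a compact properly embedded surface that has constant mean curvature and meets $\partial B^3$ orthogonally. At the equatorial disk, the linearization of the mean curvature and of the contact angle is
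\[
\mathcal Jw=\big(\Delta w,\ (\partial_\varrho w-w)|_{\partial D}\big),\qquad \Delta=\partial_{y_1}^2+\partial_{y_2}^2 .
\]
Fix $m\ge2$, and let $\mathsf G$ be the dihedral group generated by $y\mapsto\bar y$ and $y\mapsto e^{2\pi i/m}y$. All our functions and surfaces are $\mathsf G$-invariant.

\subsection{Patterns}
We use $N\ge2$ copies of $D$, called \emph{sheets} and numbered from bottom to top. \emph{Layer} $j$ lies between sheets $j$ and $j+1$.

\begin{definition}
A \emph{pattern} assigns to each layer a \emph{boundary ring}, an \emph{interior ring}, or both, in such a way that no two consecutive layers have interior rings.
\end{definition}

We write $p\in j$ if $p$ is a ring of layer $j$. Its points are the $m$ solutions of
\[
y^m=\xi_p:=(-1)^js_p .
\]
Here $s_p=1$ for a boundary ring. For an interior ring, $s_p\in[s_0,1-s_0]$ is a parameter, where the universal constant $s_0$ is chosen in Lemma~\ref{lem:mismatch}. We denote by $y_p$ any point of $p$. Choose $r_0=c_0/m$, with $c_0$ depending only on $s_0$, so that distinct points in the same or in consecutive layers are at least $10r_0$ apart, and interior points are at least $10r_0$ from $\partial D$.

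Near $y_p$ we use a conformal coordinate $x$, the distance $r=|x|$, two numbers $\mu_p,\gamma_p$, and a space $\mathcal A_p$ of harmonic functions:
\begin{itemize}
\item for an interior ring, $x=y-y_p$, $\mu_p=1$, $\gamma_p=\frac32$, and $\mathcal A_p$ is spanned by $\mathbf 1_p=1$ and $\mathbf x_p=\langle y-y_p,\,y_p/|y_p|\rangle$;
\item for a boundary ring, $x=2(y_p-y)/(y_p+y)$, $\mu_p=\frac12$, $\gamma_p=\frac12$, and $\mathcal A_p$ is spanned by $\mathbf 1_p=\langle y,y_p\rangle$.
\end{itemize}
In the second case $D$ becomes the half-plane $\operatorname{Re}x\ge0$, and $\mathcal J\mathbf 1_p=0$. Let $\chi_p(r)$ be a cutoff function equal to $1$ for $r\le r_0$ and to $0$ for $r\ge2r_0$.

\subsection{Constants}
Throughout, we assume that
\begin{equation}\label{eq:standing}
m\ge KN^2\log m,
\end{equation}
where $K$ is a large universal constant, chosen last. The letter $C$ denotes constants independent of $K$, $m$, $N$, the pattern and all parameters, and $\asymp$ means equality up to such constants. The letter $P$ denotes any quantity bounded by $m^C$. An estimate $f=O(\phi)$ for a function near $y_p$ includes the same estimate for the finitely many derivatives $(r\nabla)^kf$ that we use.

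\section{Singular Jacobi fields}\label{sec:singular}

\subsection{Green's functions}
For $|v|\le1$, let
\[
R(v)=-2\operatorname{Re}\sum_{k\ge1}\frac{v^k}{k(mk-1)}=2\int_0^1\log|1-v\sigma^m|\,\frac{\dd\sigma}{\sigma^2}.
\]
The series and the integral give
\begin{equation}\label{eq:R}
|R|\le \frac Cm,\qquad |\nabla R|\le\frac Cm\big(1+\big|\log|1-v|\big|\big),\qquad |\nabla^kR|\le C_k|1-v|^{1-k}\quad(k\ge2).
\end{equation}
For each ring $p$, define
\[
\Gamma_p(y)=m+\log|y^m-\xi_p|+\log|1-\xi_py^m|+R(\xi_py^m).
\]

\begin{lemma}\label{lem:green}
Away from the points of $p$ we have $\mathcal J\Gamma_p=0$. Moreover:
\begin{itemize}
\item[(a)] $|\Gamma_p-m|\le C$ at distance at least $r_0/2$ from the points of $p$;
\item[(b)] $\mu_p\Gamma_p=\mu_pm+\log(mr)+O(1)$ for $r\le4r_0$;
\item[(c)] $\mu_p\Gamma_p=\log r+\ell+O(Pr^{\gamma_p+1/4})$ for $r\le4r_0$, with $\ell\in\mathcal A_p$.
\end{itemize}
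\end{lemma}

\begin{proof}
Let $s_p<1$ and expand $(\partial_\varrho-1)\Gamma_p$ along $\partial D$ in a Fourier series. The constant term is $m-m=0$. The coefficient of $\xi_p^k\cos(mk\arg y)$ is
\[
\tfrac1k\big((mk+1)-(mk-1)-2\big)=0 .
\]
The case $s_p=1$ follows by continuity. Items (a)--(c) follow from \eqref{eq:R} and Taylor's theorem. In (c), the derivative transverse to the ray through $y_p$ vanishes by symmetry, and for a boundary ring the remainder is $O(Pr|\log r|)$.
\end{proof}

\subsection{Choice of the waists}
Put $E=\log N+C_0$, where $C_0$ is chosen in Lemma~\ref{lem:mismatch}. Each ring has a parameter $\zeta_p\in[-E,E]$, and these parameters determine the waist radii $\tau_p$ of the necks. For $F=(F_1,\dots,F_{N-1})$, set $F_0=F_N=0$ and $(\mathsf LF)_j=2F_j-F_{j-1}-F_{j+1}$.

\begin{lemma}\label{lem:waists}
There are $\Lambda\ge3E$, $F_j>0$ and $\tau_p>0$, depending continuously on $(\zeta_p)$, such that, with $\eps=e^{-\Lambda}/m$,
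\begin{equation}\label{eq:waists}
\sum_{p\in j}\mu_p\tau_p=\eps F_j,\qquad m\eps\,(\mathsf LF)_j=2\tau_p(\Lambda+\zeta_p)\quad\text{for all }p\in j .
\end{equation}
Moreover, $\Lambda\asymp m/N^2$, $\ 1/N\le F_j\le1$, $\ F_{j\pm1}\le2F_j$, and $\tau_p\asymp\eps F_j$ for $p\in j$.
\end{lemma}

\begin{proof}
For $\Lambda\ge3E$, let
\[
\kappa_j(\Lambda)=\sum_{p\in j}\frac{\mu_p\,m}{2(\Lambda+\zeta_p)}\asymp\frac m\Lambda .
\]
The least eigenvalue of $\operatorname{diag}(\kappa_j)\mathsf L$ is the minimum of $\langle F,\mathsf LF\rangle/\sum_j\kappa_j^{-1}F_j^2$. It is continuous and strictly decreasing in $\Lambda$. It is comparable to $m/(\Lambda N^2)$, because the least eigenvalue of $\mathsf L$ is $4\sin^2(\pi/2N)$. By \eqref{eq:standing}, it equals $1$ for exactly one $\Lambda\ge3E$, and this $\Lambda$ is comparable to $m/N^2$.

By the Perron--Frobenius theorem, the eigenvalue is simple and has a positive eigenvector $F$, which we normalize by $\max F_j=1$. Since $\mathsf LF>0$, the sequence $F_0,\dots,F_N$ is concave. This gives the bounds on $F_j$. Define $\tau_p$ by the second equation in \eqref{eq:waists}. The first one is then the eigenvalue equation, and it implies $\tau_p\asymp\eps F_j$.
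\end{proof}

In particular, waists in the same or in consecutive layers are comparable, and
\begin{equation}\label{eq:small}
\eps\le m^{-K/C},\qquad \log(1/\eps)\le P,\qquad \eps/P\le\tau_p\le C\eps .
\end{equation}
Thus every quantity of the form $P\eps^{1/8}$ is as small as we wish, once $K$ is large.

\subsection{Mismatch}
Set $U_0=U_N=0$, and define
\[
U_j=\sum_{p\in j}\mu_p\tau_p\Gamma_p,\qquad w_j=U_{j-1}-U_j .
\]
The function $w_j$ will be the approximate height of sheet $j$. For $p\in j$, Lemma~\ref{lem:green} provides $\ell_p^\pm\in\mathcal A_p$ such that, near $y_p$,
\begin{equation}\label{eq:expansion}
\begin{aligned}
w_{j+1}&=\phantom{-}\tau_p\log r+\ell_p^++O(P\eps r^{\gamma_p+1/4}),\\
w_j&=-\tau_p\log r+\ell_p^-+O(P\eps r^{\gamma_p+1/4}).
\end{aligned}
\end{equation}
The ends of a catenoid of waist $\tau$ are asymptotic to $z=\pm\tau\log(2r/\tau)$. We therefore define the \emph{vertical} and \emph{horizontal mismatch} $V_p$, $T_p$ by
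\[
\ell_p^+-\ell_p^--2\tau_p\log(2/\tau_p)\,\mathbf 1_p=V_p\mathbf 1_p+T_p\mathbf x_p .
\]
Here and below, terms containing $\mathbf x_p$ are omitted for boundary rings.

\begin{lemma}\label{lem:mismatch}
For suitable universal $s_0$ and $C_0$, the following hold, whatever the values of the other parameters:
\begin{itemize}
\item[(a)] $T_p\ge\tau_p$ if $s_p=s_0$, and $T_p\le-\tau_p$ if $s_p=1-s_0$;
\item[(b)] $V_p\ge\tau_p$ if $\zeta_p=E$, and $V_p\le-\tau_p$ if $\zeta_p=-E$.
\end{itemize}
\end{lemma}

\begin{proof}
Note that $w_{j+1}-w_j=2U_j-U_{j-1}-U_{j+1}$. Let $p\in j$ be an interior ring, and write $s=s_p$. The neighboring layers have only boundary rings, with $\xi_q=(-1)^{j+1}$. Differentiating in the radial direction,
\[
\frac{|y_p|}m\,T_p=\tau_p\Big(\frac{m-1}m-\frac{2s^2}{1-s^2}\Big)-\frac{2s}{1-s}\,\tau'-\frac s{1+s}\,\tau''+O\big(\tau_ps\,(1+|\log(1-s)|)\big).
\]
Here $\tau'$ is the waist of the boundary ring of layer $j$, or $0$ if there is none, and $\tau''$ is the sum of the waists in layers $j\pm1$. We have $0\le\tau',\tau''\le C\tau_p$, and no constant here depends on $s_0$. The right side is at least $\tau_p(\frac12-Cs)$ for small $s$. Divided by $\tau_p$, it tends uniformly to $-\infty$ as $s\to1$. This proves (a) and fixes $s_0$.

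For any ring $p\in j$, Lemma~\ref{lem:green}(a),(b) and \eqref{eq:waists} give
\[
(\ell_p^+-\ell_p^-)(y_p)=m\eps(\mathsf LF)_j+2\tau_p\log m+O(\tau_p)=2\tau_p\big(\log(1/\eps)+\zeta_p+O(1)\big).
\]
Hence $V_p=2\tau_p\big(\zeta_p+\log(\tau_p/\eps)+O(1)\big)$. As $|\log(\tau_p/\eps)|\le\log N+C$, item (b) holds for large $C_0$.
\end{proof}

The height and tilt of the necks are controlled by further parameters $\eta_p\in[-1,1]$ and, for interior rings, $\eta_p'\in[-1,1]$. Put
\[
c_p=\tfrac12(\ell_p^++\ell_p^-)+\eps\eta_p\mathbf 1_p+\eps\eta_p'\mathbf x_p,\qquad c_p^\pm=c_p\pm\tau_p\log(2/\tau_p)\,\mathbf 1_p .
\]
Then
\begin{equation}\label{eq:cl}
c_p^\pm-\ell_p^\pm=\big(\eps\eta_p\mp\tfrac12V_p\big)\mathbf 1_p+\big(\eps\eta_p'\mp\tfrac12T_p\big)\mathbf x_p ,
\end{equation}
and all coefficients of $c_p^\pm$ and $\ell_p^\pm$ are bounded by $P\eps$. Let $\mathcal B$ be the compact box of all parameters $(\zeta_p,s_p,\eta_p,\eta_p')$.

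\section{Approximate solutions}\label{sec:approx}

\subsection{Construction}
Let $\vartheta(\varrho)$ be a cutoff function, equal to $0$ for $\varrho\le1-r_0$ and to $1$ near $\varrho=1$. The map
\[
(y,z)\longmapsto\Big(\big(1-\vartheta\,(1-\sqrt{1-z^2})\big)\,y,\ z\Big)
\]
identifies $D\times(-m^{-2},m^{-2})$ with a neighborhood of the equatorial disk in $B^3$. We work in these coordinates. They are Euclidean near the interior rings, and the sphere becomes the vertical wall $\varrho=1$. The level sets of $z$ are planes. The metric is $|\dd y|^2+\dd z^2+O(P|z|)$, with derivatives bounded by $P$.

To each point $y_p$ we attach a neck of waist $\tau_p$, centered at $(y_p,c_p(y_p))$:
\begin{itemize}
\item for an interior ring, the Euclidean catenoid with axis perpendicular to the plane $z=c_p(y)$;
\item for a boundary ring, the half $\operatorname{Re}x\ge0$ of the catenoid with vertical axis in the coordinates $(x,z)$.
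\end{itemize}
Let $\tilde w_j$ be obtained from $w_j$ by adding $\chi_p(c_p^+-\ell_p^+)$ at each point of layer $j-1$, and $\chi_p(c_p^--\ell_p^-)$ at each point of layer $j$. For $r\asymp\sqrt\eps$, the two ends of the neck of $p\in j$ are graphs of
\[
c_p^\pm\pm\tau_p\log r+O(P\eps^2)+O(P\eps r^{\gamma_p+1/4}).
\]
By \eqref{eq:expansion}, they differ from $\tilde w_{j+1}$ and $\tilde w_j$ by
\begin{equation}\label{eq:glue}
O(P\eps^2)+O(P\eps r^{\gamma_p+1/4})=O(P\eps^{9/8}r^{\gamma_p}).
\end{equation}
The \emph{approximate solution} $\Sigma_0$ consists of the necks for $r\le\sqrt\eps$, of the graphs of the $\tilde w_j$ for $r\ge2\sqrt\eps$, and of a cutoff interpolation in between. It lies in $|z|\le P\eps$.

Let $\vec n$ be a transverse vector field along $\Sigma_0$ that equals $(-1)^j\partial_z$ on sheet $j$ for $r\ge2\sqrt\eps$, equals the unit normal of the model catenoid for $r\le\sqrt\eps$, and interpolates in between. It is tangent to the wall. For a small function $u$, let $\Sigma_u$ be obtained by moving each point by $u\vec n$, using the coordinates $(x,z)$ on boundary necks. Define
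\[
\mathcal H(u)=\big(H,\ -\langle\nu,\vec n_{\partial B^3}\rangle\big),
\]
where $\nu$ is the unit normal of $\Sigma_u$ on the side of $\vec n$, $H$ is the mean curvature with respect to $\nu$, and $\vec n_{\partial B^3}$ is the outer normal. Thus $\mathcal H(u)=0$ says that $\Sigma_u$ is a free boundary minimal surface.

\subsection{Weighted norms}
On a neck we use the conformal coordinates $(t,\theta)$ of the catenoid, in which the distance to the axis is $\tau_p\cosh t$. For boundary necks, $|\theta|\le\pi/2$. From now on, $r$ denotes a smooth positive function on $\Sigma_0$ that equals $\tau_p\cosh t$ on the necks and is comparable to the minimum of $r_0$ and the previous $r$ on the sheets. Let $\omega$ be a smooth weight, equal to $(r/r_0)^{\gamma_p}$ near $y_p$ and comparable to $1$ elsewhere. Fix $\alpha\in(0,1)$, and set
\[
\|u\|=\|u/\omega\|_{C^{2,\alpha}},\qquad \|(f,\psi)\|=\|r^2f/\omega\|_{C^{0,\alpha}}+\|r\psi/\omega\|_{C^{1,\alpha}(\partial\Sigma_0)} .
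\]
The H\"older norms refer to the induced metric divided by $r^2$.

For a collection $a=(a_p^+,a_p^-)$ of elements of the spaces $\mathcal A_p$, let $\mathcal Z(a)$ be the pair which on sheet $j$ equals
\[
(-1)^j\mathcal J\Big(\sum_{p\in j-1}\chi_pa_p^++\sum_{p\in j}\chi_pa_p^-\Big),
\]
the sums being extended over all points of the rings. It is supported where the $\chi_p$ are not constant. We write $|a|$ for the largest coefficient of $a$.

\begin{proposition}\label{prop:approx}
Write $\mathcal H(u)=\mathcal H(0)+\mathcal Lu+\mathcal Q(u)$, where $\mathcal L=\dd\mathcal H(0)$.
\begin{itemize}
\item[(a)] $\|\mathcal H(0)-\mathcal Z(c-\ell)\|\le P\eps^{9/8}$.
\item[(b)] Up to errors of operator norm $P\eps^{1/4}$, the operator $\mathcal L$ equals $\mathcal J$ on $\{r\ge\eps^{3/4}\}$, and equals $(r^{-2}L_0,\ \pm r^{-1}\partial_\theta)$ on $\{r\le2\eps^{1/4}\}$, where
\[
L_0=\partial_t^2+\partial_\theta^2+2\sech^2t .
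\]
\item[(c)] If $\|u\|,\|v\|\le\eps$, then $\|\mathcal Q(u)-\mathcal Q(v)\|\le P\eps^{-1/2}(\|u\|+\|v\|)\,\|u-v\|$.
\end{itemize}
\end{proposition}

\begin{proof}
Consider a graph $z=w(y)$ with $w=O(P\eps)$ over a region where $r\ge\eps^{3/4}$. In Euclidean coordinates it is parametrized by $(y+O(\vartheta w^2),w)$. With the upward normal, its mean curvature and contact angle therefore agree with $\mathcal Jw$ up to cubic terms. After multiplication by $r^2$ and $r$ respectively, these terms are $O(P\eps^3/r^2)$. For $r\ge\sqrt\eps$ their weighted norm is at most $P\eps^{5/4}$. Since $(-1)^j\mathcal J\tilde w_j=\mathcal Z(c-\ell)$, this and \eqref{eq:glue} prove (a) for $r\ge\sqrt\eps$.

Interior necks are exactly minimal. On a boundary neck, the metric is
\[
e^{2\phi(x)}|\dd x|^2+\dd z^2+O(P\eps),\qquad |\phi|\le Cr,
\]
and the model catenoid has second fundamental form $O(\tau_p/r^2)$. The deviation of the metric from the Euclidean one thus contributes $O(P\eps/r)$ to $H$. The contribution of the Christoffel symbols is a smooth function of the tangent plane, bounded by $P$ together with its derivatives. It vanishes on horizontal planes, because the level sets of $z$ are totally geodesic. The tangent planes of the neck have tilt $O(\tau_p/r)$, so this contribution is $O(P\eps/r)$ as well. The neck meets the wall orthogonally in the metric $e^{2\phi}|\dd x|^2+\dd z^2$, so the angle error is $O(P\eps)$. For $r\le\sqrt\eps$, the weighted size of these errors is $P\eps r^{1/2}\le P\eps^{5/4}$. This completes the proof of (a).

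For (b) and (c), rescale by $1/r$ about a point of $\Sigma_0$. Where $r\le2\eps^{1/4}$, the surface, the metric, the wall and $\vec n$ are $P\eps^{1/4}$-close to a catenoid or half-catenoid in flat space with its unit normal. The Jacobi operator of this model is $r^{-2}L_0$, with Neumann boundary operator. Where $r\ge\eps^{3/4}$, the surface is a graph of slope at most $P\eps^{1/4}$, and the cubic estimate above can be linearized. This gives (b).

The rescaled data are bounded by $P$ in every $C^k$ norm that we use, so the rescaled remainder is quadratic in $u/r$. As $\omega/r\le P\eps^{-1/2}$ by \eqref{eq:small}, we obtain (c).
\end{proof}

\section{The linearized problem}\label{sec:linear}
We invert $\mathcal L$, modulo the image of $\mathcal Z$, with a polynomial loss. There are two model problems. The first is well known, cf.\ \cite{MP}; a proof is given in Appendix~\ref{app}.

\begin{lemma}\label{lem:cylinder}
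On $\R\times S^1$, the operator
\[
L_0\colon(\cosh t)^\gamma C^{2,\alpha}\to(\cosh t)^\gamma C^{0,\alpha}
\]
has a bounded right inverse for $\gamma=\frac32$. For $\gamma=\frac12$, the same holds on functions that are $\pi$-periodic in $\theta$. These right inverses commute with the reflections of $S^1$.
\end{lemma}

This lemma also solves the Neumann problem on $\R\times[-\frac\pi2,\frac\pi2]$ for data even in $\theta$, with $\gamma=\frac12$. Indeed, one first subtracts a function with the prescribed normal derivative, using a bounded extension operator as in \cite[Appendix A]{BPS}. Even reflection across $\theta=\pm\frac\pi2$ then produces $\pi$-periodic data.

For the second model, regard a sheet as $D$ punctured at the points of the two adjacent layers. Let $\|\cdot\|'$ be defined like $\|\cdot\|$, with $\omega$ replaced by $\omega\,(r/r_0)^{1/4}$.

\begin{lemma}\label{lem:disk}
For each $\mathsf G$-invariant pair $\mathsf d=(f,\psi)$ with $\|\mathsf d\|<\infty$, the equation $\mathcal Jw=\mathsf d$ has a unique invariant solution $w\in H^1(D)$. It has the form $w=v+\sum\chi_pa_p$, with $a_p\in\mathcal A_p$ and
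\[
\|v\|+|a|\le P\|\mathsf d\|,\qquad \|v\|'\le P\|\mathsf d\|' .
\]
\end{lemma}

\begin{proof}
We have $f\in L^{5/4}(D)$ and $\psi\in L^{3/2}(\partial D)$, with norms at most $P\|\mathsf d\|$. The Steklov eigenvalues of $D$ on invariant functions are $0,m,2m,\dots$, and their distance from $1$ is at least $1$. Hence $w$ exists, is unique, and satisfies $\|w\|_{H^1}\le P\|\mathsf d\|$.

The remaining estimates are local, on disks or half-disks of radius comparable to $r_0$, so rescaling costs only a factor $P$. Let $\gamma$ be $\gamma_p$ or $\gamma_p+\frac14$, and note that $\gamma$ is not an integer. If $|f|\le r^{\gamma-2}$ and $|\psi|\le r^{\gamma-1}$, the standard estimates for the Newtonian and Neumann potentials show that $w$ is a polynomial of degree less than $\gamma$, plus a remainder bounded by $Pr^\gamma$. At an interior point, this polynomial belongs to $\mathcal A_p$ by symmetry. At a boundary point it is a constant, which we may replace by a multiple of $\mathbf 1_p$. Schauder estimates on dyadic annuli conclude the proof.
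\end{proof}

\begin{proposition}\label{prop:linear}
There is a linear map $\mathsf d\mapsto(u,a)$, defined on invariant pairs on $\Sigma_0$, such that
\[
\mathcal Lu+\mathcal Z(a)=\mathsf d,\qquad \|u\|+|a|\le P\|\mathsf d\| .
\]
\end{proposition}

\begin{proof}
Let $\chi(r)$ equal $1$ for $r\le\eps^{1/4}$ and $0$ for $r\ge2\eps^{1/4}$. On each neck, $\omega$ is a constant multiple of $(\cosh t)^{\gamma_p}$. By Lemma~\ref{lem:cylinder}, the model problem on the neck with data $\chi\mathsf d$ has a solution $u_1$ with $\|u_1\|\le C\|\mathsf d\|$. By Proposition~\ref{prop:approx}(b),
\[
\mathcal L(\chi u_1)=\mathsf d-\mathsf d_1+O(P\eps^{1/4}\|\mathsf d\|),
\]
where $\mathsf d_1$ consists of $(1-\chi^2)\mathsf d$ and of the commutator of the model operator with $\chi$. Thus $\mathsf d_1$ vanishes for $r\le\eps^{1/4}$, and
\[
\|\mathsf d_1\|\le C\|\mathsf d\|,\qquad \|\mathsf d_1\|'\le P\eps^{-1/16}\|\mathsf d\| .
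\]
Apply Lemma~\ref{lem:disk} on each sheet, obtaining $v$ and $a$ with $\mathcal Jv+\mathcal Z(a)=\mathsf d_1$. Let $\chi'(r)$ equal $0$ for $r\le\eps^{3/4}$ and $1$ for $r\ge2\eps^{3/4}$. Where $\chi'$ is not constant, the estimate for $\|v\|'$ bounds the weighted size of $v$ by $P\eps^{3/16-1/16}\|\mathsf d\|$. Hence $u=\chi u_1+\chi'v$ satisfies
\[
\|\mathcal Lu+\mathcal Z(a)-\mathsf d\|\le P\eps^{1/8}\|\mathsf d\|\le\tfrac12\|\mathsf d\|,\qquad \|u\|+|a|\le P\|\mathsf d\| .
\]
A Neumann series removes the error.
\end{proof}

\section{Existence of free boundary CMC stackings}\label{sec:existence}

\begin{theorem}\label{thm:main}
There is $K$ with the following property. Let $N,m\ge2$ satisfy $m\ge KN^2\log m$, and fix any pattern with $N$ sheets. For all $(h,\lambda)$ sufficiently close to $(0,0)$, there is a $\mathsf G$-invariant embedded free boundary surface with constant mean curvature $h$ in $B^3_\lambda$. It has the form $\Sigma_u$, for some parameters in $\mathcal B$ and some $u$ with $\|u\|\le P\eps^{9/8}$.
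\end{theorem}

\begin{proof}
We first take $h=\lambda=0$, and proceed in three steps.

\emph{Step 1: solving modulo $\mathcal Z$.} Using Proposition~\ref{prop:linear}, we write
\[
\mathcal Lu+\mathcal Z(a)=\mathcal Z(c-\ell)-\mathcal H(0)-\mathcal Q(u)
\]
as a fixed point problem for $u$. By Proposition~\ref{prop:approx}, it is a contraction on a ball of radius $P\eps^{9/8}$, with Lipschitz constant $P\eps^{5/8}$. For each point of $\mathcal B$, we obtain $(u,a)$ with
\begin{equation}\label{eq:reduced}
\mathcal H(u)=\mathcal Z(c-\ell-a),\qquad \|u\|+|a|\le P\eps^{9/8}.
\end{equation}
The coefficients of $a$ depend continuously on the parameters. To see this, identify the surfaces $\Sigma_0$ by a continuous family of diffeomorphisms. The right inverses of Lemmas~\ref{lem:cylinder} and \ref{lem:disk} take bounded, uniformly convergent data to bounded, $C^2$-convergent solutions, also when the parameters vary. Each term of the Neumann series and each iterate of the contraction inherits this continuity, and both processes converge uniformly on $\mathcal B$.

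\emph{Step 2: choosing the parameters.} By \eqref{eq:cl}, the system $c-\ell-a=0$ says that each of the quantities
\[
V_p,\qquad T_p,\qquad \eps\eta_p,\qquad \eps\eta_p'
\]
equals a certain continuous function on $\mathcal B$, bounded by $P\eps^{9/8}$. Associate these equations with the variables $\zeta_p$, $s_p$, $\eta_p$, $\eta_p'$, respectively. On the two faces of $\mathcal B$ where a variable is extremal, the associated quantity has opposite signs and absolute value at least $\eps/P$. This follows from Lemma~\ref{lem:mismatch} and \eqref{eq:small}. These signs are not changed by terms of size $P\eps^{9/8}$.

The Poincar\'e--Miranda theorem states that a continuous map from a box in $\R^d$ to $\R^d$ has a zero if, for each $i$, its $i$th component has opposite signs on the two $i$th faces. It provides parameters with $c-\ell-a=0$. Then $\mathcal H(u)=0$, and $\Sigma_u$ is smooth by elliptic regularity.

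\emph{Step 3: embeddedness.} For these parameters, $|c-\ell|\le P\eps^{9/8}$, so $\tilde w_j-w_j$ is negligible compared to every waist. Put $z_j=m\eps(F_{j-1}-F_j)$. By \eqref{eq:waists},
\begin{equation}\label{eq:gaps}
z_{j+1}-z_j\ge\tfrac43\Lambda\tau_p\qquad(p\in j),
\end{equation}
and $\Lambda$ is as large as we wish. Outside the disks $\{r\le2r_0\}$ about its ring points, sheet $j$ lies within $C\eps(F_{j-1}+F_j)$ of height $z_j$, by Lemma~\ref{lem:green}(a). By \eqref{eq:gaps}, these height ranges are pairwise disjoint.

Over the disk about a point of $p\in j$, Lemma~\ref{lem:green}(b) gives
\[
w_{j+1}=z_{j+1}+\tau_p\log(mr)+O(\tau_p),\qquad w_j=z_j-\tau_p\log(mr)+O(\tau_p).
\]
For $r\ge\sqrt\eps$ we have $\log(mr)\ge-\Lambda/2$, so these two graphs are at least $\tau_p$ apart. For $r\le\sqrt\eps$ they are joined by the catenoid. This part of $\Sigma_0$ is therefore embedded, and lies in the slab
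\[
z_j-C\tau_p\le z\le z_{j+1}+C\tau_p .
\]
The slab avoids the height ranges of all other sheets. If the disks of two rings overlap, their layers differ by at least $2$, and their slabs are disjoint by \eqref{eq:gaps}. Hence $\Sigma_0$ is embedded, and its different pieces are at least $\eps/P$ apart. Since $|u|\le P\eps^{9/8}$ and $|u|/r+|\nabla u|\le P\eps^{5/8}$, the surface $\Sigma_u$ is also properly embedded.

Finally, replace the Euclidean metric by that of $B^3_\lambda$, and $H$ by $H-h$. With $m$ and the pattern fixed, this changes $\mathcal H$ and its derivatives in $u$ by terms that tend to zero with $(h,\lambda)$, uniformly on $\mathcal B$. All three steps remain valid for small $(h,\lambda)$.
\end{proof}

\section{Counting surfaces in the unit ball}\label{sec:ball}

\subsection{Topology and congruence}
A \emph{block} of a pattern is a maximal set of consecutive sheets joined by layers that have boundary rings. The \emph{boundary tree} of a surface $\Sigma\subset B^3$ has one vertex for each component of $\partial B^3\setminus\partial\Sigma$, and one edge for each circle of $\partial\Sigma$.

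\begin{lemma}\label{lem:topology}
Let $\Sigma$ be given by Theorem~\ref{thm:main}, for a pattern with $n_B$ boundary rings and $n_I$ interior rings.
\begin{itemize}
\item[(a)] $\Sigma$ is connected and orientable, and $\chi(\Sigma)=N-m\,n_B-2m\,n_I$.
\item[(b)] A block with an odd number of sheets contributes one boundary circle, which separates the bands of the sphere below and above the block. A block with two sheets contributes $m$ circles bounding disjoint disks, and joins those two bands.
\item[(c)] If two such surfaces with the same $m$ are congruent, then their sequences of numbers of rings per layer agree up to reversal.
\end{itemize}
\end{lemma}

\begin{proof}
Item (a) is clear. For (b), number the sheets of the block from $1$ to $n$. Their boundaries cut the sphere into bands $R_0,\dots,R_n$. The half-necks of layer $j$ cut $R_j$ into $m$ disks, and join $R_{j-1}$ to $R_{j+1}$. This settles the case $n=2$. The points of consecutive layers alternate, so each disk of $R_j$ is joined to a piece of $R_{j-2}$ if $j\ge2$, and to a piece of $R_{j+2}$ if $j\le n-2$. If $n$ is odd, all even pieces are thus connected to $R_0$, and all odd pieces to $R_n$. There are exactly two regions, hence one circle.

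For (c), the Gauss map of $\Sigma$ is $C^1$-close, in the coordinates $(t,\theta)$, to that of the catenoid on each neck, and is nearly vertical elsewhere. For every unit vector $e$ close to the vertical, the set $\{|\langle\nu,e\rangle|>\frac12\}$ therefore has one component for each sheet. Its complement has one component for each neck, adjacent to the two sheets that the neck joins. Both surfaces are Hausdorff close to the equatorial disk, so a congruence nearly preserves the vertical axis. Hence it preserves this adjacency graph.
\end{proof}

\subsection{Proof of the Main Theorem}
Take one block of $2n+1$ sheets, followed by $b-1$ blocks of three sheets. Consecutive blocks are joined by a layer with only an interior ring. Add an interior ring to $k$ of the layers $1,3,\dots,2n-1$. This gives $\binom nk$ patterns, all with
\[
N=2n+1+3(b-1),\qquad n_B=2n+2(b-1),\qquad n_I=k+b-1 .
\]
By Lemma~\ref{lem:topology}, the resulting surfaces have $b$ boundary components and genus
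\begin{equation}\label{eq:genus}
g=(m-1)A+k,\qquad\text{where } A=n+k+2(b-1),
\end{equation}
and they form at least $\frac12\binom nk$ congruence classes.

Now let $g$ be large, and set $X=\frac12\big(g/(9K\log g)\big)^{1/3}$. We claim that there is an integer $A\in(X,2X]$ such that the fractional part of $g/A$ lies in $[\frac15,\frac13]$. Van der Corput's test \cite[Theorem 5.11]{Tit} states that, if $|f'''|\asymp\delta$ on $[X,2X]$, then
\[
\sum_{X<A\le2X}e^{2\pi if(A)}=O\big(X\delta^{1/6}+X^{1/2}\delta^{-1/6}\big).
\]
For $f(A)=qg/A$, with $q\ne0$ a fixed integer, $\delta$ is of order $(\log X)/X$, and the sum is $o(X)$. By Weyl's criterion, the numbers $g/A$ become equidistributed modulo $1$ as $g\to\infty$. This proves the claim.

Given $b\le X/12$, put
\[
m=\lfloor g/A\rfloor+1,\qquad k=g-(m-1)A,\qquad n=A-k-2(b-1).
\]
Then \eqref{eq:genus} holds, $A/5\le k\le A/3$, and $n\ge A/2$. Moreover, $N\le3A$ and
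\[
m\ge g/A\ge9KA^2\log g\ge KN^2\log m .
\]
Theorem~\ref{thm:main} applies to all these patterns, with a common neighborhood of $(h,\lambda)=(0,0)$. It yields at least
\[
\tfrac12\tbinom nk\ge\tfrac12(n/k)^k\ge\tfrac12\big(\tfrac32\big)^{X/5}
\]
congruence classes. \qed

\subsection{Isotopy classes}

\begin{theorem}\label{thm:isotopy}
There is $c>0$ such that, for infinitely many pairs $(g,b)$ with $g\to\infty$, the unit ball contains at least $\exp(c\,(g/\log g)^{1/3})$ embedded free boundary minimal surfaces of genus $g$ with $b$ boundary components, no two of which are related by a homeomorphism of $B^3$.
\end{theorem}

\begin{proof}
Take $2k+1$ blocks of three sheets, and insert a block of two sheets in $k$ of the $2k$ gaps between them. Join consecutive blocks by a layer with only an interior ring. Then $N=8k+3$, $n_B=5k+2$ and $n_I=3k$. By Lemma~\ref{lem:topology},
\[
b=2k+1+km,\qquad g=(5k+1)(m-1).
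\]
The boundary tree is a path with $2k$ inner vertices, with $m$ extra leaves attached to each of the $k$ chosen ones. It determines the choice up to reversal, so at least $\frac12\binom{2k}k\ge2^{k-1}$ nonisomorphic trees occur. For a suitable constant $K'$ and large $k$, condition \eqref{eq:standing} holds with $m=\lceil K'k^2\log k\rceil$. Then $k$ is of order $(g/\log g)^{1/3}$.
\end{proof}

\section{Stackings of Clifford tori in the three-sphere}\label{sec:sphere}

\begin{theorem}\label{thm:sphere}
There is $K$ such that, if $N\ge3$, $m\ge2$ and $m^2\ge KN^2\log m$, then $S^3$ contains at least $2^{N-3}$ pairwise noncongruent closed embedded minimal surfaces of genus $g=1+(N-1)m^2$. In particular, for some $c>0$ and infinitely many $g$, there are at least $\exp(c\,(g/\log g)^{1/3})$ of them.
\end{theorem}

\begin{proof}
Near the Clifford torus $T=\R^2/(\sqrt2\pi\Z)^2$, the round metric is
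\[
(1-\sin2z)\,\dd y_1^2+(1+\sin2z)\,\dd y_2^2+\dd z^2 ,
\]
and the Jacobi operator is $\mathcal J=\Delta+4$. Put $\delta=\sqrt2\pi/m$, and let $\mathsf G$ be generated by the reflections in the lines $y_i\in\frac\delta2\Z$. A pattern is now a sequence $\sigma_1,\dots,\sigma_{N-1}$ in $\{0,\frac12\}^2$ with $\sigma_j\ne\sigma_{j+1}$. Layer $j$ has a single ring $p$, formed by the $m^2$ points of $\delta(\Z^2+\sigma_j)$.

Each ring point lies on two perpendicular mirrors. We therefore treat the rings as we treated boundary rings, except that the necks are complete. Namely, we take $x=y-y_p$, $\mu_p=1$ and $\gamma_p=\frac12$, we let $\mathcal A_p$ be spanned by the Jacobi field $\mathbf 1_p=\cos2x_1$, and we use the catenoid with vertical axis in the coordinates $(x,z)$. The only parameters are $\zeta_p$ and $\eta_p$. We check the places where the geometry of the ball was used.

\emph{Green's functions.} The invariant eigenvalues of $-\Delta$ are $0$ or at least $2m^2$, so $\mathcal J$ is invertible on invariant functions, with uniformly bounded inverse. Let $\mathcal J\Gamma_p$ be $2\pi$ times the sum of the Dirac masses at the points of $p$. Since $T$ has area $2\pi^2$, the mean of $\Gamma_p$ is $M=m^2/(4\pi)$. After rescaling by $m$, the function $\Gamma_p-M$ is the Green's function with mean zero of $\Delta+4m^{-2}$ on a fixed torus. Hence Lemma~\ref{lem:green} holds with the additive constant $m$ replaced by $M$.

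\emph{Matching.} Replace the factor $m$ by $M$ in \eqref{eq:waists}, in $\kappa_j$ and in $z_j$, keeping $\eps=e^{-\Lambda}/m$. Then $\Lambda\asymp m^2/N^2$. The remaining assertions of Lemma~\ref{lem:waists}, the bounds \eqref{eq:small} and Lemma~\ref{lem:mismatch}(b) hold with the same proofs.

\emph{Errors.} On the sheets, the mean curvature differs from $\mathcal Jw$ by terms that are at least quadratic. After multiplication by $r^2$, they are $O(P\eps^2)+O(P\eps^3/r^2)$. On the necks, the metric is Euclidean up to $O(P\eps)$, and the level sets of $z$ have mean curvature $O(P\eps)$. So $H=O(P\eps/r)$ there, as before. Thus Proposition~\ref{prop:approx} holds.

\emph{Linear theory.} Invariant functions on a neck are $\pi$-periodic in $\theta$, so Lemma~\ref{lem:cylinder} applies with $\gamma=\frac12$. Lemma~\ref{lem:disk} holds on $T$, by the invertibility of $\mathcal J$ and the same local estimates.

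The proof of Theorem~\ref{thm:main} now gives an embedded minimal surface for every pattern. It consists of $N$ tori joined by $(N-1)m^2$ necks, and so has the stated genus.

A congruence between two of these surfaces nearly preserves $T$ and its normal direction. As in Lemma~\ref{lem:topology}(c), it preserves sheets and necks, up to reversing the order of the layers. The least distance between necks of layers $j$ and $j+1$ is close to $\delta/\sqrt2$ if $\sigma_j$ and $\sigma_{j+1}$ differ in both entries, and close to $\delta/2$ otherwise. These $N-2$ alternatives can be prescribed freely, which gives at least $2^{N-3}$ congruence classes. For the last assertion, take $m$ of order $N\sqrt{\log N}$.
\end{proof}

\begin{remark}
We do not claim that the exponent $\frac13$ is sharp. It arises because each of the $N$ layers needs about $N^2\log N$ necks in order for the necks to be small. Nor do we prove that our surfaces are equivariantly nondegenerate in the sense of \cite{BPS}, or that each pattern gives only one surface. Exponential growth in $g$, and finiteness of the number of congruence classes of each topological type, remain open as far as we know.
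\end{remark}

\appendix
\section{Proof of Lemma~\ref{lem:cylinder}}\label{app}
Let $|f|\le(\cosh t)^\gamma$, and decompose $f$ into Fourier modes in $\theta$. For modes $0$ and $\pm1$, we solve the ordinary differential equation with zero Cauchy data at $t=0$. The homogeneous solutions are $\tanh t$ and $1-t\tanh t$ for mode $0$, and $\sech t$ and $\sinh t+t\sech t$ for modes $\pm1$. For $s$ between $0$ and $t$, the kernels in the variation of constants formula are bounded by $C(1+|t-s|)$ and $Ce^{|t-s|}$, respectively. The solution is therefore bounded by $C(\cosh t)^\gamma$, provided $\gamma>0$ for mode $0$, and $\gamma>1$ for modes $\pm1$. The latter modes are absent when $f$ is $\pi$-periodic.

Now suppose that $f$ has only modes $|k|\ge2$. On such functions, $-L_0$ is coercive on $[-S,S]\times S^1$ with Dirichlet conditions. If $u$ is the solution there, then $Y(t)=\|u(t,\cdot)\|_{L^2(S^1)}$ satisfies, in the weak sense,
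\[
Y''-(4-2\sech^2t)\,Y\ge-C(\cosh t)^\gamma .
\]
For $0<\gamma<2$, the function $\beta=(\cosh t)^\gamma$ is a barrier, since
\[
\beta''-(4-2\sech^2t)\,\beta=\big(\gamma^2-4+(2+\gamma-\gamma^2)\sech^2t\big)\,\beta\le(\gamma-2)\,\beta .
\]
Hence $Y\le C\beta$, independently of $S$, and we may let $S\to\infty$. The same barrier with a slightly larger exponent shows that the solution with this growth is unique. It therefore depends linearly on $f$, and commutes with the symmetries of $S^1$. Schauder estimates on unit cylinders give the H\"older bounds. \qed

\end{document}
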